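# Transcendence and undecidability of F-signature and Hilbert–Kunz multiplicity in every characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every prime $p$ we construct strongly F-regular hypersurfaces over $\mathbb F_p$ whose F-signatures and Hilbert–Kunz multiplicities are Liouville numbers. We obtain infinitely many algebraically independent values. We also prove that no algorithm decides whether either invariant of such a hypersurface is rational. The proof transports the cohomology of line bundles on powers of an elliptic curve, exactly, into the Frobenius splitting numbers of a single equation.

## 1. Introduction

Fix a prime $p$ and put $k=\mathbb F_p$. Let $(R,\mathfrak m)$ be the local ring, of dimension $c$, of a $k$-variety at a rational point. Its Hilbert–Kunz multiplicity [Mo1] and F-signature [HL, Tu] are
$$
e_{HK}(R)=\lim_{e\to\infty}\frac{\ell(R/\mathfrak m^{[p^e]})}{p^{ce}},\qquad
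s(R)=\lim_{e\to\infty}\frac{\text{free rank of }F^e_*R}{p^{ce}} .
$$
Two long-standing problems are to determine what kind of numbers these are, and whether they can be computed exactly.

### Previous results

- Brenner [Br] constructed irrational Hilbert–Kunz multiplicities for almost all $p$.
- Das, Landsittel and Pham [DLP] constructed a transcendental epsilon multiplicity. They also obtained a homogeneous primary ideal of transcendental Hilbert–Kunz multiplicity in a normal graded domain, over any *uncountable* algebraically closed field of characteristic $p>2$ (see the accounts in [Tr, §1] and [As, §1]). Asgharzadeh [As] passed from that ideal to the maximal ideal of a subring.
- Truong [Tr] proved Monsky's conjecture on the nodal cubic in *characteristic two*, making the examples of [Mo2, Mo3, Tu] unconditional. He also gave a seven-dimensional hypersurface over $\mathbb F_2$ with transcendental Hilbert–Kunz multiplicity and F-signature.

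To my knowledge, no irrational F-signature was known in any odd characteristic, and no transcendental Hilbert–Kunz multiplicity was known over a finite field of odd characteristic. I know of no algebraic independence or undecidability result for these invariants in any characteristic.

### New results

By a *double point* we mean the local ring at the origin of a hypersurface of multiplicity two over $k$. Put $\mathbb N=\{0,1,2,\dots\}$.

**Theorem A.** For every prime $p$ there are an integer $c_0$ and strongly F-regular double points $R_c$ of dimension $c$ over $\mathbb F_p$, for all $c\ge c_0$, with the following properties.

1. The numbers $s(R_c)$ and $e_{HK}(R_c)=2-s(R_c)$ are Liouville numbers, hence transcendental.
2. The numbers $s(R_c)$, $c\ge c_0$, are algebraically independent over $\mathbb Q$.

**Theorem B.** Fix any prime $p$. From a polynomial $D\in\mathbb Z[a_1,\dots,a_m]$ one can compute the equation of a strongly F-regular double point $R_D$, with $e_{HK}(R_D)=2-s(R_D)$, and a rational number $\alpha_D$ such that:

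- if $D$ has no zero in $\mathbb N^m$, then $s(R_D)=\alpha_D$;
- otherwise $s(R_D)$ is a Liouville number.

Consequently, no algorithm decides from the equation of a strongly F-regular hypersurface over $\mathbb F_p$ whether its F-signature is rational, whether it is algebraic, or whether it equals a given rational number. The same holds for Hilbert–Kunz multiplicity.

Both theorems follow from a realization theorem. For $a,a'\in\mathbb N$, write $a\preceq a'$ if each base-$p$ digit of $a$ is at most the corresponding digit of $a'$. A *system* consists of a polynomial $P\in\mathbb Z[Q,a_1,\dots,a_n]$ and finitely many *digit conditions* $a_\mu\preceq a_\nu$ with $\mu\neq\nu$. Its counting function is
$$
N(e)=\#\{a\in\{0,\dots,p^e-1\}^n : P(p^e,a)=0 \text{ and the digit conditions hold}\}.
$$

**Theorem C.** For every system and every sufficiently large $c$, there are a strongly F-regular double point $R$ of dimension $c$ and rational numbers $\alpha$ and $\gamma>0$ such that
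$$
s(R)=2-e_{HK}(R)=\alpha-\gamma\sum_{e\ge0}\frac{N(e)}{p^{ce}} .
$$
The bound on $c$, the equation of $R$, and the numbers $\alpha,\gamma$ are computable.

The dimensions obtained are large, and we do not try to minimize them.

### Method and credit

The key idea comes from [DLP]. There a local colength is expressed as a lattice sum of dimensions of spaces of sections on an abelian surface $E\times E$. The curved boundary of the nef cone then produces the arithmetic.

We use $E^g$ and all cohomological degrees, so that this boundary is replaced by an arbitrary symmetric determinantal hypersurface. We also keep the lattice sum exact instead of passing to an integral. It then detects the integer points of a prescribed hypersurface (§6). The one-ideal formula of [DLP] is replaced by two exact transfers: from cohomology to ranks of matrices (§§4–5), and from ranks to F-signature (§3).

Section 2 follows the Jordan block calculus of Han and Monsky [HM]. Obtaining multiplicities as values of generating series goes back to Monsky [Mo3]. The determinantal representation in §6 is in the style of [Va, HMV], and digit conditions are used as in [JM]. An analogous undecidability theorem for $\ell^2$-Betti numbers is due to Grabowski [Gr].

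## 2. Ranks and Jordan blocks

For a list of variables $t=(t_1,\dots,t_N)$ and an integer $b\geq1$, put $T_b(t)=k[t]/(t_1^b,\dots,t_N^b)$. If $B$ is a matrix of polynomials acting on a finite-dimensional module $V$, then $\operatorname{rk}(B\mid V)$ denotes the $k$-rank of the induced map between powers of $V$. For $f\in k[t]$ and $q=p^e$, put
$$a_e(f)=\operatorname{rk}(f^{q-1}\mid T_q(t)).$$

We use two published facts. If $R$ is the local ring of $f=0$ at the origin, the free rank of $F^e_*R$ is $a_e(f)$ [Fe, AE]. In particular, $R$ is F-pure, hence reduced, when $a_1(f)>0$. A reduced F-finite local ring with positive F-signature is strongly F-regular [AL].

For a single variable $t$ and $1\le b\le q$ we have $t^{q-b}T_q(t)\cong T_b(t)$. Hence
$$
\operatorname{rk}(t^{q-b}B\mid V\otimes T_q(t))=\operatorname{rk}(B\mid V\otimes T_b(t)).\tag{2.1}
$$
If $b$ is a power of $p$ and $J\subset k[t_1,\dots,t_N]$ has finite colength, flatness of Frobenius gives
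$$
\operatorname{rk}(f^{b}\mid k[t]/J^{[b]})=b^N\operatorname{rk}(f\mid k[t]/J).\tag{2.2}
$$

**Lemma 2.1.** Let $q$ be a power of $p$. Let $f$ act on $V$ with $f^q=0$. Let $\tau$ act nilpotently on $W$, with Jordan blocks of sizes $b_1,\dots,b_m\le q$. Then
$$
\operatorname{rk}\big((\tau-f)^{q-1}\mid V\otimes W\big)=\sum_i\operatorname{rk}(f^{q-b_i}\mid V).
$$

*Proof.* We may assume $W=k[\tau]/(\tau^b)$. Put $\Omega=(\tau-f)^{q-1}=\sum_{i<q}\tau^if^{q-1-i}$. Since $\tau\Omega=f\Omega$, the image of $\Omega$ is $\Omega(V\otimes1)$. Moreover, $\Omega(v\otimes 1)=\sum_{i<b}f^{q-1-i}v\otimes\tau^i$ vanishes exactly when $f^{q-b}v=0$. ∎

Put $\theta(y_1,y_2)=y_1^{p+1}+y_2^{p+1}$.

**Lemma 2.2.** Let $q=p^e$.

1. If $e\ge1$, then $z^p$ has $p$ Jordan blocks of size $q/p$ on $T_q(z)$.
2. On $T_q(u,v)$, the element $uv$ has one block of size $q$ and two blocks of each size $1,\dots,q-1$. On $uT_q(u,v)$ it has two blocks of each size $1,\dots,q-1$.
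3. On $T_q(y_1,y_2)$, the element $\theta$ has $(p^2-1)p^i$ blocks of size $p^i$ for each $0\le i<e$, and one further block of size $1$.

*Proof.* Parts 1 and 2 are read off from monomial bases.

For part 3, let $V_e$ be $T_{p^e}(y)$, with $\tau$ acting as $y^{p+1}$. Let $\tau$ act on tensor products as $\tau\otimes1+1\otimes\tau$. We must decompose $V_e\otimes V_e$. The case $e=0$ is clear.

The module $V_e$ is a sum of $p+1$ cyclic modules, possibly zero, whose lengths differ by at most one and add up to $p^e$. Put $Q=p^{e-1}$ and $\Lambda=k[\tau]/(\tau^Q)$. If $l_0,\dots,l_p$ are the lengths for $V_{e-1}$, then $Q-l_0,\dots,Q-l_p$ are those for $V_e$. So there are exact sequences
$$
0\to V_e\to\Lambda^{p+1}\to V_{e-1}\to0,\qquad 0\to V_{e-1}\to\Lambda^{p+1}\to V_e\to0 .
$$
For any finite $\Lambda$-module $W$, the module $\Lambda\otimes W$ is free over $\Lambda$. Indeed, $\tau^Q$ kills it, and $\tau^{Q-1}$ has rank $\dim W$ on it by Lemma 2.1.

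Tensor the first sequence with $V_e$ and the second with $V_{e-1}$. By Schanuel's lemma, $V_e^{\otimes2}$ and $V_{e-1}^{\otimes2}$ agree up to free summands. Comparing dimensions gives
$$V_e^{\otimes2}\cong V_{e-1}^{\otimes2}\oplus\Lambda^{(p^2-1)Q}.$$
Induction finishes the proof. ∎

Combining the lemmas, whenever $f^q=0$ on $V$ we get
$$
\operatorname{rk}\big((uv-f)^{q-1}\mid V\otimes T_q(u,v)\big)=\dim V+2\sum_{a\ge1}\operatorname{rk}(f^a\mid V),\tag{2.3}
$$
$$
\operatorname{rk}\big((\theta-f)^{q-1}\mid V\otimes T_q(y_1,y_2)\big)=\operatorname{rk}(f^{q-1}\mid V)+(p^2-1)\sum_{i=0}^{e-1}p^i\operatorname{rk}(f^{q-p^i}\mid V).\tag{2.4}
$$
The right side of (2.3) does not depend on $q$.

## 3. From a matrix to a hypersurface

For a matrix $B$ over $k[x_1,\dots,x_d]$, put $\rho_B(q)=\operatorname{rk}(B\mid T_q(x))$.

**Proposition 3.1.** For all sufficiently large $c$ there are an explicit strongly F-regular double point $R$ of dimension $c$ and an explicit $\alpha\in\mathbb Q$ with
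$$
s(R)=2-e_{HK}(R)=\alpha+\beta\sum_{j\ge2}\frac{\rho_B(p^j)}{p^{cj}},\qquad \beta=\frac{4p^6(p^2-1)}{p^2+1}.
$$

*Proof.* Replacing $B$ by $B\oplus(1)$ adds $q^d$ to $\rho_B(q)$, which only changes $\alpha$. So assume that some entry of $B$ is $1$. Let $r$ be the number of rows plus the number of columns. By adding zero rows we may assume $r\ge5$ and $c=d+r+7$.

Take a variable $Y_i$ for each row and a variable $Y'_j$ for each column. Let $Y$ denote the list of these $r$ variables, and let $\pi$ be their product. With new variables $z,u,v,w,y_1,\dots,y_4$, define
$$
H=\sum_{i,j}B_{ij}(x)\frac{\pi^{p-1}}{Y_iY'_j},\qquad
F=\big(\theta(y_1,y_2)-z\pi\big)\,(uv+H-z^p),
$$
$$
G=w(w+F)-\theta(y_3,y_4).
$$
Let $R$ be the local ring of $G=0$ at the origin. It is a double point of dimension $d+r+7=c$.

**Step 1: the element $H$.** It is homogeneous in $Y$ of degree $r(p-1)-2$, while the top degree of $T_p(Y)$ is $r(p-1)$. Since $r\ge5$, we have $H^2=0$ on $T_q(x)\otimes T_p(Y)$, and $H$ can be nonzero only on the parts of $Y$-degree $0$, $1$ and $2$.

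Because some entry of $B$ is $1$, the map $H$ is injective on degree $0$ and sends degree $2$ onto the top degree. On degree $1$ its matrix is $B\oplus B^{\mathsf T}$. The module $T_q(x)$ is self-dual, so $\rho_{B^{\mathsf T}}=\rho_B$. Thus $H$ has rank $2q^d+2\rho_B(q)$. By (2.3),
$$
\omega_j:=\operatorname{rk}\big((uv+H)^{p-1}\mid T_{p^j}(x)\otimes T_p(Y,u,v)\big)=(p^r+4)p^{jd}+4\rho_B(p^j).\tag{3.1}
$$

**Step 2: the numbers $a_e(F)$.** Let $q=p^e$ with $e\ge1$. Apply (2.4) with $f=z\pi$ and with $V$ the image of $(uv+H-z^p)^{q-1}$. Then use (2.1). This gives
$$a_e(F)=\sigma_0+(p^2-1)\sum_{i=0}^{e-1}p^i\sigma_i,$$
where
$$
\sigma_i=\operatorname{rk}\big((uv+H-z^p)^{q-1}\mid T_q(x,u,v)\otimes T_{p^i}(z,Y)\big).
$$
Clearly $\sigma_0=q^d$.

Let $i\ge1$ and $b=p^i$. Since $z^p-H\in(z,Y)$, its $b$-th power vanishes on $T_q(x)\otimes T_b(z,Y)$. By (2.3) we may therefore replace $T_q(u,v)$ by $T_b(u,v)$, and the exponent $q-1$ by $b-1$. Next apply Lemma 2.1 with $\tau=z^p$, and then (2.2):
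$$
\sigma_i=p\,\operatorname{rk}\big((uv+H)^{(p-1)b/p}\mid T_q(x)\otimes T_b(Y,u,v)\big)
=p\,(b/p)^{d+r+2}\,\omega_{e-i+1}.
$$
Since $d+r+3=c-4$, we obtain
$$
a_e(F)=p^{de+2}+p^2(p^2-1)\sum_{j=2}^e p^{(e-j)(c-4)}\omega_j.\tag{3.2}
$$

**Step 3: the F-signature.** The polynomial $\tilde F=w(w+F)$ lies in a ring of $c-1$ variables. We have $\tilde F^{q-1}\equiv w^{q-1}F^{q-1}$ modulo $w^q$, so $a_e(\tilde F)=a_e(F)$. By (2.4) and (2.2),
$$
a_e(G)=a_e(F)+(p^2-1)\sum_{i=0}^{e-1}p^{ic}a_{e-i}(F).
$$
Divide by $p^{ce}$, use $a_e(F)\le p^{(c-2)e}$, and let $e\to\infty$. With (3.2) this gives
$$
s(R)=(p^2-1)\sum_{e\ge1}\frac{a_e(F)}{p^{ce}}
=\frac{p^2(p^2-1)}{p^{r+7}-1}+\frac{p^2(p^2-1)^2}{1-p^{-4}}\sum_{j\ge2}\frac{\omega_j}{p^{cj}} .
$$
Substituting (3.1) gives the stated formula. Since $a_1(G)>0$ and $s(R)>0$, the ring $R$ is strongly F-regular.

**Step 4: the Hilbert–Kunz multiplicity** (compare [HL]). Let $A$ be the polynomial ring modulo the $q$-th powers of all variables except $w$. The element $G$ is monic in $w$, so it is a nonzerodivisor on $A$, and $\ell(A/GA)=2q^c$.

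In $A$ we have $G^q=w^{2q}$. So multiplication by $G^{q-1}$ embeds $A/GA$ in $A/w^{2q}A$, and
$$w^q(A/GA)\cong w^qG^{q-1}(A/w^{2q}A)\cong G^{q-1}(A/w^qA).$$
Therefore $\ell(R/\mathfrak m^{[q]})=2q^c-a_e(G)$, and $e_{HK}(R)=2-s(R)$. ∎

## 4. Matrices with recurrent entries

From now on each variable of a polynomial ring $S$ carries a *type* in $\{0,\dots,n\}$. For $b=(b_0,\dots,b_n)\in\mathbb Z_{\ge1}^{n+1}$, put
$$T_b(S)=S/(x^{b_\nu}: x\text{ a variable of type }\nu,\ 0\le\nu\le n).$$
The $b_\nu$ need not be powers of $p$.

A sequence $r(1),r(2),\dots$ in $S$ is *recurrent* if it eventually satisfies a monic linear recurrence with coefficients in $S$. By companion matrices and the Cayley–Hamilton theorem, this is equivalent to
$$r(m)=CD^{m-1}C'\quad\text{for all }m\ge1,$$
for some row $C$, square matrix $D$ and column $C'$ over $S$. Sums, products and shifts of recurrent sequences are recurrent.

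A *recurrent matrix* $B(b)$ is a matrix of fixed size whose entries are finite sums of products $r_0(b_0)\cdots r_n(b_n)$ of recurrent sequences.

**Lemma 4.1.** For every recurrent matrix $B(b)$ over $S$, there are a polynomial ring $S'\supseteq S$, a matrix $B'$ over $S'$ independent of $b$, and a polynomial $\Pi\in\mathbb Z[b]$ such that, for all $b$,
$$
\operatorname{rk}(B'\mid T_b(S'))=\Pi(b)+\operatorname{rk}(B(b)\mid T_b(S)).
$$

*Proof.* We remove the dependence on one coordinate $m=b_\nu$ at a time. Using block sums, write $B(b)=CD^{m-1}C'$, where $D$ is a square matrix over $S$ and $C,C'$ are recurrent matrices not involving $b_\nu$. Adjoin variables $\epsilon,\eta,y$ of type $\nu$, and put
$$
D_1=\begin{pmatrix}0&0\\ C'&\epsilon D\end{pmatrix},\qquad
C_1=\begin{pmatrix}0&C\end{pmatrix}D_1,\qquad
D_2=\begin{pmatrix}\eta D_1&0\\ C_1&0\end{pmatrix}.
$$
Here $D_1$ and $D_2$ are square; let $M$ be the size of $D_2$.

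Work over $\Lambda=T_b(S)\otimes T_m(\epsilon,\eta)$. Then $C_1D_1^{m-1}=\begin{pmatrix}\epsilon^{m-1}B(b)&0\end{pmatrix}$. Hence the only nonzero block of $D_2^m$ is $(\epsilon\eta)^{m-1}B(b)$, and
$$\operatorname{rk}(D_2^m\mid\Lambda)=\operatorname{rk}(B(b)\mid T_b(S)).$$
The cokernel of $yI-D_2$ on $\Lambda\otimes T_m(y)$ is the cokernel of $D_2^m$ on $\Lambda$. So $yI-D_2$ has rank
$$Mm^2(m-1)\dim T_b(S)+\operatorname{rk}(B(b)\mid T_b(S)).$$
The first term is a polynomial in $b$. The matrix $yI-D_2$ is recurrent and involves only those coordinates of $b$ that occur in $C$ or $C'$. Repeat with the remaining coordinates. ∎

**Lemma 4.2.** Let $t_\nu$ have type $\nu$. Suppose that $\Psi=\sum_b\psi(b)t^b\in k[[t_0,\dots,t_n]]$ is a rational function regular at the origin. Then there is a recurrent $1\times1$ matrix over $k[t]$ whose rank on $T_b(k[t])$ is $1$ if $\psi(b)\ne0$, and $0$ otherwise.

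*Proof.* Apply $\Psi\mapsto(\Psi-\Psi|_{t_\nu=0})/t_\nu$ for every $\nu$. The result $\Psi'=\sum_{b\ge\mathbf 1}\psi(b)t^{b-\mathbf 1}$ is again rational and regular at the origin.

Its homogeneous components therefore form a recurrent sequence, so the component of degree $m$ is $CD^mC'$ for suitable $C,D,C'$. The element $CD^{b_0-1}\cdots D^{b_n-1}C'$ is the component of degree $\sum_\nu(b_\nu-1)$. Its image in $T_b(k[t])$ is the socle element $\psi(b)t^{b-\mathbf 1}$. ∎

## 5. Cohomology is a rank function

**Proposition 5.1.** Let $X$ be a projective $k$-scheme, $\mathcal F$ a coherent sheaf, $L_0,\dots,L_n$ line bundles, and $\mathcal I\subset\mathbb N$ a finite set. There are a matrix $B$ over a polynomial ring $S$ and a polynomial $\Pi\in\mathbb Q[b]$ such that, whenever all $b_\nu$ are large,
$$
\operatorname{rk}(B\mid T_b(S))=\Pi(b)-\sum_{i\in\mathcal I}h^i\big(X,\mathcal F\otimes L_0^{b_0}\otimes\dots\otimes L_n^{b_n}\big).
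$$

*Proof.* **Step 1: reduction to explicit linear maps.** Write each $L_\nu$ as a difference of very ample bundles. This embeds $X$ in $\mathbf P=(\mathbb P^a\times\mathbb P^a)^{n+1}$ for some $a\geq 1$, with $L_\nu$ the restriction of $\mathcal O(1,-1)$ from the $\nu$-th pair. Let $x^\nu$ and $x'^\nu$ be the coordinates on that pair.

Resolve $\mathcal F$ on $\mathbf P$ by bundles $\mathcal E_j=\mathcal O(-d_j,\dots,-d_j)^{r_j}$ with $d_0<d_1<\cdots$. The terms with $j\le\dim\mathbf P+1$ suffice to compute the cohomology of every twist of $\mathcal F$.

When all $b_\nu$ are large, each of these terms, twisted by $\mathcal O(b_0,-b_0,\dots,b_n,-b_n)$, has cohomology only in degree $(n+1)a$. The dimension of that group is polynomial in $b$. The groups in the proposition are the homology groups of the resulting complex of vector spaces. So the sum of the $h^i$ is a polynomial minus a sum of ranks of differentials.

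Each differential has the form
$$
\Phi:\Big(\bigotimes_\nu k[x^\nu]_{m_\nu-\delta}\otimes k[x'^\nu]^*_{m'_\nu}\Big)^{r}\longrightarrow
\Big(\bigotimes_\nu k[x^\nu]_{m_\nu}\otimes k[x'^\nu]^*_{m'_\nu-\delta}\Big)^{r'}.\tag{5.1}
$$
Subscripts denote degrees, and $m_\nu-b_\nu$ and $m'_\nu-b_\nu$ are constants. The matrix $\Phi$ is independent of $b$, and its entries have degree $\delta$ in each set of coordinates. They act on the dual factors by transposed multiplication.

**Step 2: an auxiliary Gorenstein algebra.** Take variables $x_0,\dots,x_a,u_0,\dots,u_a$ and integers $0\le m<N$. Put
$$
\Theta_{m,N}=\sum_{|\lambda|=m}\prod_{i=0}^a(x_iu_i)^{N-1-\lambda_i}\in T_N(x,u),\qquad
\Gamma_m=k[x,u]/\operatorname{Ann}\Theta_{m,N}.
$$
Then $\Gamma_m\cong\Theta_{m,N}T_N(x,u)$ as a module. So $\Gamma_m$ is a bigraded Artinian Gorenstein algebra with socle in bidegree $(m,m)$.

Write $\vee$ for the coordinatewise maximum. The product $x^\beta u^\gamma\Theta_{m,N}$ is nonzero exactly when $|\beta\vee\gamma|\le m$. It depends only on the pair $(\beta-\gamma,|\beta\vee\gamma|)$, and different pairs give disjoint sets of monomials. Hence $\Gamma_m$ has the basis
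$$
x^\beta u^\gamma(x_0u_0)^l,\qquad \beta,\gamma\text{ with disjoint supports},\quad|\beta|+|\gamma|+l\le m .
$$
This basis and Gorenstein duality give the following facts, and their analogues with $x$ and $u$ interchanged.

- (i) For $0\le j\le m$, we have $(\Gamma_m)_{(j,0)}=k[x]_j$ and $(\Gamma_m)_{(j,m)}\cong k[x]_{m-j}^*$, compatibly with the action of $x$.
- (ii) The ideal $(x)^{\delta+1}\Gamma_m$ is the part of $x$-degree greater than $\delta$. Its annihilator is the part of $x$-degree at least $m-\delta$, and has the same dimension as $\Gamma_m/(x)^{\delta+1}\Gamma_m$.
- (iii) For fixed $\delta$, both $\dim\Gamma_m$ and $\dim\Gamma_m/(x)^{\delta+1}\Gamma_m$ are polynomials in $m$ for $m\ge\delta$.

For (iii), the first dimension is $\sum_s2^s\binom{a+1}{s}\binom{m+1}{s+1}$. In the second there are finitely many choices of $(\beta,l)$, and for each choice the number of $\gamma$ is a binomial coefficient polynomial in $m$.

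**Step 3: isolating the map (5.1).** Let $\Gamma=\bigotimes_\nu\Gamma_{m_\nu}\otimes\Gamma_{m'_\nu}$, in the variables $(x^\nu,u^\nu)$ and $(x'^\nu,u'^\nu)$. Put
$$
I=\sum_\nu\big((x^\nu)^{\delta+1}+(u'^\nu)\big),\qquad I'=\sum_\nu\big((u^\nu)+(x'^\nu)^{\delta+1}\big).
$$
The matrix $\Phi$ induces a map $\bar\Phi:(0:_\Gamma I)^r\to(\Gamma/I'\Gamma)^{r'}$. It raises every $x^\nu$-degree and $x'^\nu$-degree by $\delta$, and preserves the other degrees.

By (ii), only one multidegree of the source can have nonzero image: the one with bidegree $(m_\nu-\delta,0)$ in each $\Gamma_{m_\nu}$ and $(0,m'_\nu)$ in each $\Gamma_{m'_\nu}$. By (i), the map in this multidegree is (5.1). So $\bar\Phi$ has the same rank as (5.1).

Using generators of $I$ and $I'$, choose fixed matrices $K$ and $J$ with $\ker K=(0:_\Gamma I)^r$ and $\operatorname{im}J=(I'\Gamma)^{r'}$. Put
$$\tilde\Phi=\begin{pmatrix}\Phi&J\\K&0\end{pmatrix}.$$
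Then
$$
\operatorname{rk}(\tilde\Phi\mid\Gamma)=\operatorname{rk}(K\mid\Gamma)+\operatorname{rk}(J\mid\Gamma)+\operatorname{rk}\bar\Phi .
$$
Both $0:_\Gamma I$ and $\Gamma/I'\Gamma$ are tensor products over the factors of $\Gamma$. By (ii) and (iii), the first two terms on the right are therefore polynomials in $b$ for large $b_\nu$.

**Step 4: recurrence.** Let $\Theta(b)$ be the product of all the $\Theta_{m_\nu,2b_\nu}$ and $\Theta_{m'_\nu,2b_\nu}$. Let $\tilde S$ be the polynomial ring in all the variables of $\Gamma$, where superscript $\nu$ means type $\nu$. Then
$$\operatorname{rk}(\tilde\Phi\mid\Gamma)=\operatorname{rk}\big(\Theta(b)\tilde\Phi\mid T_{2b}(\tilde S)\big).$$

With $W=\prod_ix_iu_i$, the polynomial $\Theta_{m,N}$ is $W^{N-1-m}$ times the coefficient of $Z^m$ in
$$\prod_i\Big(1-Z\frac{W}{x_iu_i}\Big)^{-1}.$$
For $N=2b_\nu$ and $m=b_\nu+\text{constant}$, both factors are recurrent in $b_\nu$, where we set them to zero for small $b_\nu$. So $\Theta(b)\tilde\Phi$ is a recurrent matrix.

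The ring $\tilde S$ is free over the subring $S_0$ generated by the squares of its variables. Regarding these squares as variables of the same types, we have $T_{2b}(\tilde S)=\tilde S\otimes_{S_0}T_b(S_0)$. Replace each entry of $\Theta(b)\tilde\Phi$ by its multiplication matrix over $S_0$. The result is a recurrent matrix over $S_0$ whose rank on $T_b(S_0)$ is a polynomial plus the rank of (5.1).

The ring $S_0$ is the same for all differentials. Take the direct sum of these matrices over the differentials occurring in Step 1, with multiplicity, and apply Lemma 4.1. ∎

Taking $n=0$ and applying Proposition 3.1 gives an F-signature counterpart of the one-ideal formula of [DLP].

**Corollary 5.2.** Let $\mathcal F$ be a coherent sheaf and $L$ a line bundle on a projective $k$-scheme $X$, and let $i\geq0$. For all large $c$ there is a strongly F-regular double point $R$ of dimension $c$ with
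$$s(R)+\frac{4p^6(p^2-1)}{p^2+1}\sum_{e\ge0}\frac{h^i(X,\mathcal F\otimes L^{p^e})}{p^{ce}}\in\mathbb Q .$$

## 6. Abelian varieties detect integer points

We write $[\,\cdot\,]$ for the indicator of a condition.

**Lemma 6.1.** Let $E$ be an elliptic curve over $k$ and let $P\in\mathbb Z[b_0,\dots,b_n]$. There are line bundles $\mathcal F,L_0,\dots,L_n$ on some power $E^g$ such that, for all $b\in\mathbb Z^{n+1}$,
$$
\sum_ih^i\big(E^g,\mathcal F\otimes L_0^{b_0}\otimes\dots\otimes L_n^{b_n}\big)=2P(b)^2-1+2\,[P(b)=0].
$$

*Proof.* Consider a square matrix with ones on the diagonal, with $-b_{\nu_1},\dots,-b_{\nu_t}$ on the superdiagonal, and with zeros elsewhere. The upper right entry of its inverse is $b_{\nu_1}\cdots b_{\nu_t}$. Taking one such block for each monomial of $P^2$, we can write
$$P^2=v^{\mathsf T}C(b)^{-1}w .$$
Here $v,w$ are integer vectors, and $C(b)$ is unipotent with integral affine-linear entries. By the Schur complement formula, the symmetric matrix
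$$
A(b)=\begin{pmatrix}0&C(b)&w\\ C(b)^{\mathsf T}&0&v\\ w^{\mathsf T}&v^{\mathsf T}&1\end{pmatrix}=A_*+\sum_\nu b_\nu A_\nu
$$
has determinant $\pm(1-2P(b)^2)$. This integer is odd, hence nonzero. Let $g$ be the size of $A(b)$.

Identify $E^g$ with its dual by the product polarization. A vector $\xi\in\mathbb Z^g$ defines a homomorphism $E^g\to E$. The pullback $L$ of the degree-one bundle of the origin has associated homomorphism $\phi_L=\xi\xi^{\mathsf T}$.

The matrices $\xi\xi^{\mathsf T}$ for $\xi=e_i$ and $\xi=e_i+e_j$ ($i<j$) form a basis of the group of symmetric integer matrices. So there is a homomorphism $A\mapsto\mathcal L(A)$ from this group to $\operatorname{Pic}(E^g)$ with $\phi_{\mathcal L(A)}=A$. If $\det A\ne0$, Smith normal form shows that $A$ is an isogeny of degree $(\det A)^2$.

We now use the Riemann–Roch and vanishing theorems of [Mu, §16], which hold in every characteristic. They state that if $\phi_L$ is an isogeny, then $\chi(L)^2=\deg\phi_L$ and exactly one cohomology group of $L$ is nonzero. Hence
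$$\sum_ih^i(E^g,\mathcal L(A(b)))=|\det A(b)|=|1-2P(b)^2|.$$
This is the required number. Take $\mathcal F=\mathcal L(A_*)$ and $L_\nu=\mathcal L(A_\nu)$. ∎

### Proof of Theorem C

Let the system be given, with polynomial $P(Q,a)$. Make the substitution
$$b_0=pQ,\qquad b_\nu=(p-1)Q+a_\nu\quad(1\le\nu\le n).\tag{6.1}$$
After clearing denominators, $P(Q,a)=0$ becomes $\tilde P(b)=0$ with $\tilde P\in\mathbb Z[b]$. Lemma 6.1 and Proposition 5.1 give a matrix $B_0$ and a polynomial $\Pi_0$ such that the rank of $B_0$ is
$$\Pi_0(b)-2\,[\tilde P(b)=0]$$
whenever all $b_\nu$ are large.

**Step 1: the digit conditions.** Let $\chi(b)$ be the indicator of the following conditions:

- $pb_\nu\ge(p-1)b_0$ for $1\le\nu\le n$;
- $\binom{b_\nu}{b_\mu}\not\equiv0\pmod p$ for each digit condition $a_\mu\preceq a_\nu$.

Each condition says that the coefficient of $t^b$ in a certain power series over $k$ is nonzero. The series are, respectively,
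$$
\frac{\sum_{i<p}(t_0t_\nu)^i}{(1-t_0^pt_\nu^{p-1})(1-t_\nu)}\qquad\text{and}\qquad\frac1{1-t_\nu-t_\nu t_\mu},
$$
multiplied by $(1-t_\kappa)^{-1}$ for each remaining index $\kappa$.

Apply Lemma 4.2 to each series, using new variables each time, and multiply $B_0$ by the resulting elements. This multiplies its rank by $\chi(b)$. If $b_0$ is large and $\chi(b)=1$, then all $b_\nu$ are large. So Lemma 4.1 gives a fixed matrix $B_1$ over a ring $S_1$, and a polynomial $\Pi_1$, such that
$$
\operatorname{rk}(B_1\mid T_b(S_1))=\Pi_1(b)+\chi(b)\big(\Pi_0(b)-2\,[\tilde P(b)=0]\big)\tag{6.2}
$$
for all large $b_0$ and **all** $b_1,\dots,b_n\ge1$.

**Step 2: the lattice sum.** Let $f_\nu$ be the product of the variables of type $\nu$ in $S_1$. Each type occurs, by Step 1. Adjoin variables $u_\nu,v_\nu$ for $1\le\nu\le n$, and put
$$
B_2(q)=B_1\prod_{\nu=1}^nu_\nu(u_\nu v_\nu-f_\nu)^{q-1}.
$$
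Let $q$ be a power of $p$, and truncate every variable at its $q$-th power. For each $\nu$ in turn, apply Lemma 2.1, Lemma 2.2(2) and (2.1). We find that $B_2(q)$ has rank
$$
2^n\sum_{b_1,\dots,b_n=1}^{q-1}\operatorname{rk}\big(B_1\mid T_{(q,b_1,\dots,b_n)}(S_1)\big).\tag{6.3}
$$
The matrix $B_2(q)$ is recurrent in $q$. Lemma 4.1, now with a single type, gives a fixed matrix $B$ such that $\rho_B(q)$ equals (6.3) plus a polynomial in $q$.

Take $Q=p^e$ and $q=pQ$. Under (6.1), the inequalities in Step 1 restrict the sum (6.3) to $0\le a_\nu<Q$. The numbers $b_1,\dots,b_n$ then all have leading digit $p-1$. By Lucas's theorem, the binomial conditions become exactly the digit conditions. Let $\mathcal A_e$ be the set of $a\in\{0,\dots,Q-1\}^n$ satisfying them. By (6.2), for large $e$,
$$
\rho_B(p^{e+1})=\lambda(e)-2^{n+1}N(e),\qquad \lambda(e)=\Pi_2(p^e)+\sum_{a\in\mathcal A_e}\Pi_3(p^e,a),\tag{6.4}
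$$
where $\Pi_2$ and $\Pi_3$ are polynomials over $\mathbb Q$.

**Step 3: $\lambda$ contributes a rational number.** Each element of $\mathcal A_{e+1}$ is uniquely of the form $pa+a'$ with $a\in\mathcal A_e$ and $a'\in\mathcal A_1$. So the vector of sums
$$\sum_{a\in\mathcal A_e}p^{ej}a^\kappa,\qquad j+|\kappa|\le\deg\Pi_3,$$
is multiplied by a fixed integer matrix when $e$ increases by one. Hence $\sum_e\lambda(e)Z^e\in\mathbb Q(Z)$. For large $c$ this series converges at $Z=p^{-c}$, and its value is rational.

Now apply Proposition 3.1 to $B$ and substitute (6.4). The finitely many small values of $e$ change the result by a rational number. We obtain the formula of Theorem C, with $\gamma=2^{n+1}\beta p^{-c}$.

**Step 4: effectivity.** Every construction above is an explicit operation on matrices, except for the embedding and resolution in Step 1 of Proposition 5.1. There $X=E^g$ and the divisors are explicit over $\mathbb F_p$. Their spaces of sections, a closed embedding, a multigraded module representing $\mathcal F$, and its successive syzygies are computable by Gröbner bases.

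To obtain terms of the form $\mathcal O(-d_j,\dots,-d_j)^{r_j}$, take $d_j$ larger than $d_{j-1}$ and than every coordinate of the degrees of the generators at that stage. Then use a basis of the component of degree $(d_j,\dots,d_j)$.

All thresholds and polynomials $\Pi$ are then explicit, and the finitely many initial values of $\rho_B$ and $N$ can be computed directly. So the bound on $c$, the equation $G$, and $\alpha,\gamma$ are computable. ∎

## 7. Proofs of Theorems A and B

Put $g(j)=(j+1)(p^j-1)$ for $j\ge1$. This function is strictly increasing.

**Lemma 7.1.** Let $T=p^t$. Consider the following conditions on $U,V,I,J,J',K,M\in\mathbb N$:
$$
pUV=T,\qquad (pU-1)I=T-1,\qquad I^2=J+TJ',
$$
$$
K=(U-1)I,\qquad J\preceq K,\qquad I=U-1+(pU-1)M .
$$
They have a solution if and only if $t=g(j)$ for some $j\ge1$. In that case the solution is unique, $U=p^j$, and all the unknowns are less than $T$.

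*Proof.* The first equation says that $U=p^j$ and that $A=pU$ divides $T$. The second then says that $T=A^m$ for some $m\ge1$, and that $I=1+A+\dots+A^{m-1}$.

So $K<T$, and all $m$ base-$A$ digits of $K$ equal $U-1=p^j-1$. Therefore $J\preceq K$ holds exactly when $J<T$ and all base-$A$ digits of $J$ are less than $U$. The third equation gives
$$J\equiv\sum_{i<m}(i+1)A^i\pmod T .$$
If $m\ge U$, the digit of $J$ at $A^{U-1}$ equals $U$, because no carry occurs up to that position. This is not allowed. If $m<U$, the residue has digits $1,\dots,m$, all of which are allowed. So the first five conditions amount to $T=A^m$ with $1\le m\le U-1$.

Finally, $I\equiv m\pmod{A-1}$, $I\ge m$, and $U-1<A-1$. So the last equation is solvable exactly when $m=U-1$, that is, when $t=g(j)$. This determines $j$, and $j$ determines all the unknowns. The displayed equations show that they are less than $T$. ∎

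Form a system $\mathcal S_0$ from two copies of these conditions. In the first copy take $T=Q$. In the second take $T$ to be the unknown $U$ of the first. Combine all the equations into one by summing squares. By Lemma 7.1, the counting function of $\mathcal S_0$ is the indicator of the set of numbers
$$e_l=g(g(l)),\qquad l\ge1 .$$
We have $e_{l+1}/e_l\ge p^{\,g(l+1)-g(l)}\to\infty$.

**Lemma 7.2.** Let $c>m\ge0$ be integers. Let $N_l$ be integers with $0\le N_l\le p^{me_l}$, infinitely many of them nonzero. Then $\xi=\sum_lN_lp^{-ce_l}$ is a Liouville number. So is $\alpha+\gamma\xi$ for all rational $\alpha$ and $\gamma\neq0$.

*Proof.* The $l$-th partial sum has denominator dividing $p^{ce_l}$. The remainder is positive and at most $2p^{-e_{l+1}}$. Since $e_{l+1}/e_l\to\infty$, the number $\xi$ is Liouville. A rational affine change alters denominators and errors only by bounded factors. ∎

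*Proof of Theorem A.* Theorem C, applied to $\mathcal S_0$, gives for all large $c$ a strongly F-regular double point $R_c$ of dimension $c$ with
$$s(R_c)=2-e_{HK}(R_c)=\alpha_c-\gamma_c\,\xi_c,\qquad \xi_c=\sum_{l\ge1}p^{-ce_l}.$$
Part 1 follows from Lemma 7.2.

For part 2, suppose that the $\xi_c$ are algebraically dependent. Choose a nonzero integer polynomial $\Phi$ of least total degree vanishing at a point $\xi=(\xi_{c_1},\dots,\xi_{c_t})$, where $c_1<\dots<c_t$ and every variable occurs in $\Phi$. By minimality, $\partial_1\Phi(\xi)\ne0$.

Let $\xi^{(l)}$ be the vector of $l$-th partial sums. The $i$-th coordinate of $\xi-\xi^{(l)}$ is asymptotic to $p^{-c_ie_{l+1}}$. Taylor's formula gives
$$\Phi(\xi^{(l)})\sim-\partial_1\Phi(\xi)\,p^{-c_1e_{l+1}} .$$
So for large $l$, the value $\Phi(\xi^{(l)})$ is a nonzero rational number of size $O(p^{-c_1e_{l+1}})$. Its denominator divides $p^{c_te_l\deg\Phi}$. This contradicts $e_{l+1}/e_l\to\infty$. ∎

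*Proof of Theorem B.* Add to $\mathcal S_0$ the equation $D=0$ in $m$ new unknowns. The new counting function vanishes outside $\{e_l\}$. Its value $N_l$ at $e_l$ is the number of zeros of $D$ in $\{0,\dots,p^{e_l}-1\}^m$. Theorem C, with $c>m$, computes $R_D$, $\alpha_D$ and $\gamma_D>0$ such that
$$s(R_D)=2-e_{HK}(R_D)=\alpha_D-\gamma_D\sum_{l\ge1}N_l\,p^{-ce_l}.$$
If $D$ has no zero in $\mathbb N^m$, the sum vanishes. Otherwise $1\le N_l\le p^{me_l}$ for all large $l$, and both invariants are Liouville numbers by Lemma 7.2.

An algorithm for any of the questions in Theorem B would therefore decide whether an arbitrary integer polynomial has a zero in the natural numbers. By the theorem of Davis, Putnam, Robinson and Matiyasevich [Ma], no such algorithm exists. ∎

## References

[AE] I. Aberbach and F. Enescu, *The structure of F-pure rings*, Math. Z. 250 (2005).

[AL] I. Aberbach and G. Leuschke, *The F-signature and strong F-regularity*, Math. Res. Lett. 10 (2003).

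[As] M. Asgharzadeh, *Perfect closure detects injective dimension*, arXiv:2606.30416.

[Br] H. Brenner, *Irrational Hilbert–Kunz multiplicities*, arXiv:1305.5873.

[DLP] S. Das, S. Landsittel and V. A. Pham, *Transcendental epsilon multiplicity via divisor volumes*, arXiv preprint, June 2026.

[Fe] R. Fedder, *F-purity and rational singularity*, Trans. Amer. Math. Soc. 278 (1983).

[Gr] Ł. Grabowski, *Vanishing of $\ell^2$-cohomology as a computational problem*, Bull. London Math. Soc. 47 (2015).

[HL] C. Huneke and G. Leuschke, *Two theorems about maximal Cohen–Macaulay modules*, Math. Ann. 324 (2002).

[HM] C. Han and P. Monsky, *Some surprising Hilbert–Kunz functions*, Math. Z. 214 (1993).

[HMV] J. W. Helton, S. McCullough and V. Vinnikov, *Noncommutative convexity arises from linear matrix inequalities*, J. Funct. Anal. 240 (2006).

[JM] J. P. Jones and Yu. Matiyasevich, *Register machine proof of the theorem on exponential Diophantine representation of enumerable sets*, J. Symbolic Logic 49 (1984).

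[Ma] Yu. Matiyasevich, *Hilbert's Tenth Problem*, MIT Press, 1993.

[Mo1] P. Monsky, *The Hilbert–Kunz function*, Math. Ann. 263 (1983).

[Mo2] P. Monsky, *Rationality of Hilbert–Kunz multiplicities: a likely counterexample*, Michigan Math. J. 57 (2008).

[Mo3] P. Monsky, *Transcendence of some Hilbert–Kunz multiplicities (modulo a conjecture)*, arXiv:0908.0971.

[Mu] D. Mumford, *Abelian Varieties*, Oxford University Press, 1970.

[Tr] H. L. Truong, *Monsky's nodal cubic and the arithmetic of Frobenius invariants*, arXiv:2611.30790.

[Tu] K. Tucker, *F-signature exists*, Invent. Math. 190 (2012).

[Va] L. Valiant, *Completeness classes in algebra*, Proc. 11th ACM Symposium on Theory of Computing (1979).
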